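\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\begin{document}

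\title{Fluctuation exponents of spherical mixed $p$-spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuation exponent of the free energy and ground-state energy for a class of zero-field spherical spin glasses with full replica symmetry breaking. Suppose that the Hamiltonian has a quadratic term and that the next degree present is $p$, and set $\theta=\frac{p-3}{3(p-2)}$. For every finite mixture and at every temperature, the fluctuations are at most $N^{\theta+o(1)}$. Without a quadratic term they are at most $N^{o(1)}$. If $p\geq4$ and the mixture satisfies an explicit inequality, they are exactly $N^{\theta+o(1)}$ throughout the low-temperature phase, zero temperature included. In particular, the ground-state energy of the full-RSB $2+4$ model fluctuates on the scale $N^{1/6+o(1)}$. The proof derives TAP equations and a stability inequality at mesoscopic scales under a tilted law of the disorder.
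\end{abstract}

\maketitle

\section{Introduction}
Throughout, $|\cdot|$ denotes the Euclidean norm of vectors and tensors, the Hilbert--Schmidt norm of operators, and the cardinality of finite sets. The $L^r$ norm of a random variable is $\|\cdot\|_r$.

Fix integers $3\leq p\leq P$, numbers $\gamma_p>0$ and $\gamma_{p+1},\ldots,\gamma_P\geq0$, and $\varkappa\in\{0,1\}$. Let $V$ be the direct sum of the spaces of symmetric tensors over $\R^N$ of degrees $p,\ldots,P$, and set
\begin{equation*}
\xi(r):=\sum_{\ell=p}^P\gamma_\ell^2r^\ell
\qquad\text{and}\qquad
\phi(x):=\sqrt N\,(\gamma_\ell x^{\otimes\ell})_{\ell=p}^P\in V.
\end{equation*}
Let $Y$ be a standard Gaussian vector in $V$, and let $J$ be an independent GOE matrix with limiting spectrum $[-2,2]$. On the unit sphere of $\R^N$, consider
\begin{equation}\label{eq:H}
H_N(x):=\frac{\varkappa N}2\,x\cdot Jx+Y\cdot\phi(x).
\end{equation}
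Its covariance is $N(\varkappa R^2/2+\xi(R))$, where $R=x\cdot x'$. Up to a constant factor, every finite zero-field mixture other than the pure 2-spin model is of this form. With $\d x$ the uniform probability measure, the extensive free energy and the ground-state energy are
\begin{equation*}
X_{N,\beta}:=\frac1\beta\log\int e^{\beta H_N(x)}\,\d x
\qquad\text{and}\qquad
X_{N,\infty}:=\max_xH_N(x).
\end{equation*}
Define
\begin{equation*}
\theta:=\frac{p-3}{3(p-2)}\quad\text{if }\varkappa=1,
\qquad\text{and}\qquad
\theta:=0\quad\text{if }\varkappa=0.
\end{equation*}
For the lower bounds, we assume that
\begin{equation}\label{eq:M}
\varkappa=1,\qquad p\geq4,\qquad\text{and}\qquad
(q+\xi'(q))^2<q^2(1+\xi''(q))\quad\text{for every }q\in(0,1].
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:M}, and let $\beta\in(1,\infty]$. For every $1\leq r<\infty$, we have
\begin{equation}\label{eq:main}
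\|X_{N,\beta}-\E X_{N,\beta}\|_r=N^{\theta+o(1)}.
\end{equation}
Moreover, for every $\varepsilon>0$,
\begin{equation}\label{eq:anti}
\lim_{N\to\infty}\sup_{y\in\R}\P\left(|X_{N,\beta}-y|\leq N^{\theta-\varepsilon}\right)=0.
\end{equation}
\end{theorem}

The standard criterion for full replica symmetry breaking (RSB) on the whole overlap range is that $(1+\xi'')^{-1/2}$ be concave on $[0,1]$; see \cite{talagrand,chen-sen,subag-full}. The critical inverse temperature is then $1$. For $p\geq4$, this criterion implies the inequality in \eqref{eq:M}: bound the concave function from below by its chord on $[0,q]$ and integrate $1+\xi''$. For $\xi(r)=\gamma^2r^p$, the inequality reads $\gamma^2<1-3/p$. The exponents for $p=4,5,6$ are $\frac16,\frac29,\frac14$, and they increase to the Tracy--Widom exponent $\frac13$ as $p\to\infty$.

The upper bound requires no assumption on the mixture or on the phase.

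\begin{theorem}\label{thm:upper}
For every model \eqref{eq:H}, every $\beta\in(0,\infty]$, and every $1\leq r<\infty$, we have
\begin{equation*}
\|X_{N,\beta}-\E X_{N,\beta}\|_r\leq N^{\theta+o(1)}.
\end{equation*}
\end{theorem}

Thus any interaction of higher degree, however weak, destroys the $N^{1/3}$ fluctuations of the 2-spin model. If there is a cubic term, or no quadratic term, the fluctuations are smaller than every power of $N$. We also identify the exponent of the conditional upper tail.

\begin{theorem}\label{thm:tail}
Under the hypotheses of Theorem~\ref{thm:main}, let $y=N^a$ with $0<a<1-\theta$. Then
\begin{equation*}
\P\left(X_{N,\beta}-\E[X_{N,\beta}\,|\,J]\geq yN^\theta\,\middle|\,J\right)=\exp\left(-y^{\frac{3(p-2)}{2p-3}+o(1)}\right),
\end{equation*}
where $o(1)$ tends to zero in probability. For $p=4$, the tail exponent is $6/5$.
\end{theorem}

We do not remove the factors $N^{o(1)}$ or identify a limiting law, and we do not claim that \eqref{eq:M} is necessary.

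\smallskip
\noindent\textbf{Method.}
We condition on $J$ and tilt the law of $Y$ by a high power of the excess free energy. Under the tilted law, a noisy observation of $Y$ determines a magnetization vector. Rotation invariance forces this vector to solve a TAP equation near the spectral edge of $J$. A transport argument shows that the vector moves when the noise level changes, and comparing two noise levels gives a stability inequality. Together, the two relations yield the upper bound. For $p\geq4$, they also force a fixed fraction of the magnetization onto the top eigenvectors of $J$. Iterating this fact from about $N/\log N$ eigenvectors down to $N^\varepsilon$ eigenvectors yields the lower bound. The Parisi formula is not used.

\smallskip
\noindent\textbf{Related works.}
The limit of $X_{N,\beta}/N$ is given by the Crisanti--Sommers formula \cite{crisanti-sommers,talagrand,chen-spherical}. Limits have recently been identified for non-convex multi-species and vector spherical models as well \cite{chen-mourrat,chen-vector,cxz}. For the pure 2-spin model, Baik and Lee \cite{baik-lee} proved Tracy--Widom fluctuations at low temperature. Chen, Xiang, and Zhang \cite{cxz} obtain such fluctuations for quadratic vector models under hypotheses on the spectral edge. Their work was our starting point: we ask what remains of the edge mechanism when the Hamiltonian is not quadratic.

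For pure models with $p\geq3$, the ground-state energy and the free energy at very low temperature are tight after centering \cite{subag-zeitouni,subag-geometry}. For even mixtures, Chen and Sen \cite{chen-sen} proved that $\Var X_{N,\infty}=o(N)$ at zero field, and a central limit theorem in a field. Using replicas, Lacroix-A-Chez-Toine, Fyodorov, and Le Doussal \cite{lfl} found that the rate function of the ground-state energy vanishes with a mixture-dependent exponent $\eta$. They conjectured that the energy per spin fluctuates on the scale $N^{-1/\eta}$. Theorems~\ref{thm:main} and~\ref{thm:tail} prove a relation of this form, with $\eta=1/(1-\theta)$. Rigorous large deviations at speed $N$, for Ising spins, appear in \cite{cgklm}.

For the Ising Sherrington--Kirkpatrick model, the predictions $1/6$ and $6/5$ go back to \cite{kondor,parisi-rizzo}. Quantitative bounds were obtained in \cite{aronow-lopatto}, and the preprints \cite{openai} establish the scale $N^{1/6}$ and a limiting law for each fixed $1<\beta<\infty$. We use none of these results. Theorem~\ref{thm:main} concerns a different model, covers infinitely many exponents, and includes the ground state.

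The main external inputs are Ehrhard's inequality \cite{ehrhard}, used as in \cite{paouris-valettas}, and eigenvalue rigidity \cite{eyy}. The process in Section~\ref{sec:tap} is F\"ollmer's; see \cite{lehec}. Controlling a posterior covariance by a quadratic variation is familiar from stochastic localization \cite{eldan}. The relations in Lemma~\ref{lem:tap} are versions of the equations of \cite{tap} and of the stability condition of \cite{at}.

\smallskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} fixes conventions and records Gaussian identities. Section~\ref{sec:tap} analyzes the tilted law. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}, and Section~\ref{sec:lower} proves Theorems~\ref{thm:main} and~\ref{thm:tail}. Appendix~\ref{app} constructs the magnetization.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Set $L:=\log N$. A positive deterministic sequence is \emph{tame} if it is at most $N^{o(1)}$, and \emph{negligible} if it is $O(N^{-c})$ for some $c>0$. We write $a\prec b$ or $b\succ a$ if $a$ is at most a tame multiple of $b$. The letter $\omega$ denotes a negligible sequence that may change from line to line. \emph{With high probability} means outside an event of negligible probability. The symbols $\preceq,\succeq$ denote the positive semidefinite order.

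We fix $\beta_0>0$ and allow any sequence $\beta=\beta_N\in[\beta_0,\infty)$. Constants $c,C>0$ depend only on $\xi$ and $\beta_0$, and inequalities are asserted for large $N$. An estimate proved for every sequence of parameters is uniform in them, as one sees by taking the worst sequence. In particular, the case $\beta=\infty$ follows by letting $\beta\to\infty$ at fixed $N$.

Let $2\cos\varphi_j$, with $\varphi_j\in(0,\pi)$, be the point with semicircle mass $(j-\frac12)/N$ to its right. The angles $\varphi_j$ have limiting density $\frac2\pi\sin^2\varphi$. A deterministic sequence of spectra $\lambda_1\geq\cdots\geq\lambda_N$ is \emph{regular} if, uniformly in $j$,
\begin{equation}\label{eq:rigid}
|\lambda_j-2\cos\varphi_j|\prec N^{-2/3}\min\{j,N+1-j\}^{-1/3}.
\end{equation}
By \cite[Theorem 2.2]{eyy}, the spectrum of $J$ satisfies \eqref{eq:rigid}, with a fixed tame factor, outside an event of probability $O(N^{-K})$ for every $K$.

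The law of $Y$ is rotation invariant, so we may replace $\varkappa J$ by a deterministic matrix $\operatorname{diag}(\lambda)$. We write $X=X(\lambda)$ for the resulting free energy and $\la\cdot\ra$ for the Gibbs average. Unless $J$ is mentioned, $\P$ and $\E$ refer to $Y$ only. The spectrum \emph{flattened at $k$} is $\lambda_j^{[k]}:=\min\{\lambda_j,\lambda_k\}$, so that $\lambda^{[1]}=\lambda$. Put
\begin{equation*}
Q_k:=\sum_{j\leq k}x_j^2,\qquad
\eta_k:=(k/N)^{2/3},\qquad
\sq_k:=(k/N)^{\frac1{3(p-2)}},\qquad
E_k:=N^\theta k^{1-\theta}.
\end{equation*}
For $\varkappa=1$, we have $\sq_k^p=(k/N)^{1-2\theta}$, $\sq_k^{p-3}=(k/N)^\theta$, and $E_k=N\eta_k\sq_k=(Nk\sq_k^p)^{1/2}$.

\subsection{Convexity and invariance}
The function $Y\mapsto X$ is convex and $C\sqrt N$-Lipschitz. By Ehrhard's inequality \cite{ehrhard}, the function $y\mapsto\Phi^{-1}(\P(X\leq y))$ is concave, where $\Phi$ is the normal distribution function. Hence $X$ has the law of $\psi(g)$, with $g$ standard normal and $\psi$ convex and nondecreasing. Define
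\begin{equation*}
X_*:=\psi(0)\qquad\text{and}\qquad\Sigma_D=\Sigma_D(\lambda):=\|(X-X_*)_+\|_D.
\end{equation*}
The inequality $\psi(0)-\psi(-z)\leq\psi(z)-\psi(0)$ and Gaussian concentration give
\begin{equation}\label{eq:Sigma}
\|(X-X_*)_-\|_D\leq\Sigma_D,\qquad\|X-\E X\|_D\leq4\Sigma_D,\qquad\text{and}\qquad\Sigma_D\leq C\sqrt{ND}.
\end{equation}

\begin{lemma}\label{lem:ward}
Let $\Psi\geq0$ be bounded, Lipschitz, and nondecreasing. For $i\neq j$,
\begin{equation}\label{eq:ward0}
\E\Psi(X)\la x_i^2-x_j^2\ra=N(\lambda_i-\lambda_j)\,\E\left[\Psi'(X)\la x_ix_j\ra^2+\beta\Psi(X)\bigl(\la x_i^2x_j^2\ra-\la x_ix_j\ra^2\bigr)\right].
\end{equation}
In particular, $\E\Psi(X)\la x_j^2\ra$ is nonincreasing in $j$.
\end{lemma}

\begin{proof}
As a function of the matrix of the quadratic term, $\E\Psi(X)\la xx^{\mathsf T}\ra$ commutes with orthogonal conjugation. Differentiate its $(i,j)$ entry along the rotation of the $(i,j)$ plane.
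\end{proof}

Finally, let $G$ have a smooth density $e^U$ with respect to a standard Gaussian measure. For a vector field $u$, set $\hat\delta(u):=G\cdot u-\operatorname{div}u$ and $\delta(u):=\hat\delta(u)-\nabla U\cdot u$, so that $\E[\zeta\,\delta(u)]=\E[\nabla_u\zeta]$. Two integrations by parts, with $\partial_k\hat\delta(u')=u'_k+\hat\delta(\partial_ku')$, give
\begin{align}
\E[\delta(u)\hat\delta(u')]&=\E\left[u\cdot u'+\nabla U\cdot\nabla_uu'+\Tr(\nabla u\nabla u')\right],\label{eq:ibp1}\\
\E[\delta(u)^2]&=\E\left[|u|^2-u\cdot\nabla^2U\,u+\Tr(\nabla u\nabla u)\right].\label{eq:ibp2}
\end{align}
All fields to which we apply these identities have polynomial growth, together with their derivatives.

\section{TAP equations under a tilted law}\label{sec:tap}

\begin{proposition}\label{prop:key}
Consider a regular spectrum flattened at $k\leq2N/L$. Fix $\varepsilon>0$, and let $N^\varepsilon\leq D_0\leq N$ with $k\prec D_0$. Put $\Sigma:=\Sigma_{D_0}$, and suppose that, for some tame $M\geq L$,
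\begin{equation}\label{eq:hyp}
\Sigma\succ E_{D_0}\qquad\text{and}\qquad\Sigma_{MD_0}=o(M\Sigma).
\end{equation}
\begin{enumerate}
\item We have $\Sigma\prec E_{D_0}$. This also holds for $\lambda=0$, with $\theta=0$.
\item If $p\geq4$ and $k\geq D_0$, then $\Sigma\leq CE_{D_0}$.
\item If \eqref{eq:M} holds and $k\geq D_0$, then
$\E\bigl\la\1\bigl\{Q_k\geq c\,(k\Sigma^2/(ND_0^2))^{1/p}\bigr\}\bigr\ra\geq N^{-D_0}$.
\end{enumerate}
\end{proposition}

The proof occupies this section. We write $\lambda$ for the flattened spectrum and pass to subsequences freely. The case $\lambda=0$ is treated at the end.

\subsection{The tilted law}
Let $F:=\max\{X-X_*,\Sigma/2\}$, so that $\Sigma\leq\|F\|_{D_0}\leq\|F\|_{4D_0}\leq M\Sigma$. On $[D_0,2D_0]$, the derivative of the convex function $r\mapsto\log\E F^r$ lies between $\log\Sigma$ and $\log(M^2\Sigma)$. Choose $D$ in this interval at which the second derivative is at most $2D_0^{-1}\log M$. Define
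\begin{equation*}
\d\mu:=\frac{F^D}{\E F^D}\,\d\P,\qquad
f:=\frac DF\1\{X-X_*>\Sigma/2\},\qquad\text{and}\qquad
n:=De^{-\E_\mu\log F}.
\end{equation*}
Since $\Var_\mu(\log F)\leq\omega$ and $\mu(F=\Sigma/2)\leq2^{-D}$, we have
\begin{equation}\label{eq:n}
n\leq D/\Sigma\prec(D/N)^\theta,\qquad0\leq f\leq2M^2n,\qquad\text{and}\qquad\E_\mu(f/n-1)^2\leq\omega.
\end{equation}

Under $\P$, realize $Y$ as the value at time $1$ of a Brownian motion $(Y_t)$. Given the path, sample $x$ from the Gibbs measure. Set
\begin{equation*}
F_t(y):=\E[F^D\,|\,Y_t=y]^{1/D},\quad
U_t:=D\log\frac{F_t}{\|F\|_D},\quad
v_t:=\nabla U_t,\quad
\cH_t:=\nabla^2U_t.
\end{equation*}
These functions are evaluated at $Y_t$ unless stated otherwise. Under $\mu$, the density of $Y_t$ relative to its law under $\P$ is $e^{U_t}$. By Girsanov's theorem and It\^o's formula, there is a $\mu$-Brownian motion $W$ such that
\begin{equation*}
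\d U_t=v_t\cdot\d W_t+\tfrac12|v_t|^2\,\d t,\qquad\d v_t=\cH_t\,\d W_t,\qquad\text{and}\qquad v_t=\E_\mu[f\phi(x)\,|\,Y_t].
\end{equation*}
Differentiating $F_t^D$ twice, and dropping the positive contribution of the kink of $F$, gives
\begin{equation}\label{eq:convex}
\frac{D\,\nabla^2F_t}{F_t}=\cH_t+\frac{v_t\otimes v_t}D
\succeq\left(1-\frac1D\right)\Cov_\mu(f\nabla X\,|\,Y_t)+\E_\mu[f\nabla^2X\,|\,Y_t]\succeq0.
\end{equation}
Here $\nabla^2X$ is $\beta$ times the Gibbs covariance of $\phi(x)$, and $f\prec\beta$. Consequently,
\begin{equation}\label{eq:cov}
|\Cov_\mu(f\phi(x)\,|\,Y_t)|\prec|\cH_t|+|v_t|^2/D.
\end{equation}

\begin{lemma}\label{lem:window}
There is $\tau\in(0,\frac12]$ such that $w:=\E_\mu|v_{1-\tau}|^2$ satisfies $cD/L\leq w\tau\leq CLD$. For $t\in[1-\tau,1-\tau/4]$, we have $\E_\mu|v_t|^2\geq w$ and $\E_\mu|v_t|^4\leq CL^4w^2$.
\end{lemma}

\begin{proof}
Put $b:=D/n$. With $\mu$-probability at least $\frac12$, we have $F=X-X_*\in[b/2,2b]$, and therefore $\E F^D\leq2(2b)^D$. Write $\P(X-X_*\geq b/2)=\Phi(-z)$. Convexity of $\psi$ gives $\P(X-X_*\geq4b)\geq\Phi(-8z)$. Hence $\Phi(-8z)\leq2^{1-D}$, so $z^2\geq cD$. An event of $\mu$-probability at least $\frac12$ thus has $\P$-probability at most $e^{-cD}$. It follows that the relative entropy satisfies
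\begin{equation*}
\frac12\int_0^1\E_\mu|v_t|^2\,\d t=\E_\mu U_1\geq cD.
\end{equation*}
The integrand is nondecreasing and at most $N^2$, so some dyadic $\tau\in[N^{-3},\frac12]$ satisfies $w\tau\geq cD/L$. Since $v$ is a martingale,
\begin{equation*}
\tfrac12(1-t)|v_t|^2\leq\E_\mu[U_1-U_t\,|\,Y_t]\leq D\,\E_\mu[\log(2F/\Sigma)\,|\,Y_t].
\end{equation*}
The $L^2(\mu)$ norm of $\log(2F/\Sigma)$ is at most $CL$, which proves the upper bounds.
\end{proof}

Define $\bar q$ by $w=n^2N\bar q^p$. Since $D\prec w\leq Cn^2N$, equation \eqref{eq:n} gives
\begin{equation}\label{eq:qbar}
\sq_D\prec\bar q\leq C\qquad\text{and}\qquad n\prec(D/N)^\theta\prec\bar q^{p-3}.
\end{equation}
Independently of everything else, choose $t_1$ uniformly in $[1-\tau,1-3\tau/4]$ and $t_2-t_1$ uniformly in $[0,\tau L^{-10}]$. From now on $\mu$ includes this choice, and probabilities refer to $\mu$ by default. Lemma~\ref{lem:window} and $\d v_t=\cH_t\,\d W_t$ give, for $a\in\{1,2\}$,
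\begin{equation}\label{eq:hess}
\E_\mu\left[|\cH_{t_a}|^2+|v_{t_a}|^4/D\right]\leq CL^5w/\tau\leq\omega w^2
\qquad\text{and}\qquad
\E_\mu|v_{t_2}-v_{t_1}|^2\leq CL^{-8}w.
\end{equation}

\subsection{The magnetization}
Set $\rho_t:=\E_\mu[fxx^{\mathsf T}\,|\,Y_t]$. By \eqref{eq:cov} and \eqref{eq:hess}, the conditional covariance of $f\phi(x)$ at time $t_a$ has norm at most $\omega w$ with high probability. Appendix~\ref{app} deduces the following.

\begin{lemma}\label{lem:rank}
For $a\in\{1,2\}$, there is a function $m_a$ of $(t_a,Y_{t_a})$, with values in the unit ball, such that with high probability on the event $w/8\leq|v_{t_a}|^2\leq L^{10}w$,
\begin{equation*}
|v_{t_a}-n\phi(m_a)|\leq\omega\sqrt w,\qquad
|\rho_{t_a}-nm_am_a^{\mathsf T}|\leq\omega n\bar q,\qquad
\E_\mu[xx^{\mathsf T}\,|\,Y_{t_a}]\succeq\tfrac12m_am_a^{\mathsf T}.
\end{equation*}
\end{lemma}

Write $q_a:=|m_a|^2$ and $s_a:=t_a\xi'(q_a)$. By the Paley--Zygmund and Markov inequalities, the event
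\begin{equation*}
\cE:=\left\{w/2\leq|v_{t_1}|^2\leq L^9w,\quad|v_{t_2}-v_{t_1}|^2\leq w/L\right\}
\end{equation*}
has probability at least $cL^{-4}$. We shall repeatedly remove from $\cE$ events of probability $O(L^{-7})$, without changing its name. On $\cE$, we have $c\bar q^p\leq q_1^p\leq CL^9\bar q^p$, $q_2=(1+o(1))q_1$, and $s_2=(1+o(1))s_1$.

If $\Xi$ is a function of $(t_1,Y_{t_1})$, the covariance bound gives $|(v_{t_2}-v_{t_1})\cdot\Xi|\leq\omega\sqrt w|\Xi|$ with high probability. Taking $\Xi=m_1^{\otimes\ell}$, we get $(m_1\cdot m_2)^\ell=q_1^\ell+O(\omega\bar q^p)$ whenever $\gamma_\ell>0$. If $m_1\cdot m_2<0$, the components of odd degree are therefore negligible, and we may replace $m_2$ by $-m_2$. Taking next the symmetrization of $m_1^{\otimes(p-1)}\otimes g$, for a vector $g$ depending on $(t_1,Y_{t_1})$, we obtain with high probability on $\cE$
\begin{equation}\label{eq:orth}
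|(m_2-m_1)\cdot g|\leq\omega\sqrt{\bar q}\,|g|.
\end{equation}

The next lemma shows that the two times are distinguishable at this precision. It is the main use of the second condition in \eqref{eq:hyp}.

\begin{lemma}\label{lem:move}
We may assume that $s_2-s_1\succ s_1$ on $\cE$.
\end{lemma}

\begin{proof}
By \eqref{eq:orth}, we have $q_2\geq q_1-\omega\bar q$. If $\tau\succ1$, it suffices to remove the event $t_2-t_1\leq\tau L^{-17}$. We may thus assume that $\tau$ is negligible.

\step{Step 1: A lower bound on the Hessian.}
Fix $t\in[1-\tau,1-\tau/4]$. Let $\mathcal B$ be the set of $y\in V$ at which
\begin{equation*}
\frac w8\leq|v_t|^2\leq L^{10}w,\qquad
\frac{y\cdot v_t}t-\Tr\cH_t\leq2|v_t|^2,\qquad
U_t\leq DL,\qquad
|\cH_t|^2\leq\frac{w^2}{MD}.
\end{equation*}
We claim that $\mu(Y_t\in\mathcal B)\leq1/N$. Otherwise, there is a subset $\mathcal B'$ of $\mu$-probability at least $N^{-2}$ on which $F_t|v_t|^2$ varies by a factor at most $2$. Choose a constant $b>0$ such that $\sigma:=bF_t/D$ satisfies $MD\leq\sigma|v_t|^2\leq2MD$ on $\mathcal B'$. Note that $\sigma\leq16MD/w\leq1$ there. By \eqref{eq:convex}, the map
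\begin{equation*}
\Theta(y):=y+b\nabla F_t(y)=y+\sigma v_t(y)
\end{equation*}
is injective, and $F_t\circ\Theta\geq F_t(1+\sigma|v_t|^2/D)\geq M\Sigma/2$ on $\mathcal B'$. We use $\log\det(1+B)\geq\Tr B-|B|^2/2$ for $B\succeq0$. On $\mathcal B'$, the logarithm of the Jacobian of $\Theta$ with respect to the Gaussian law of $Y_t$ is then at least
\begin{equation*}
-\sigma\left(\frac{y\cdot v_t}t-\Tr\cH_t\right)-\sigma^2\left(|v_t|^2+|\cH_t|^2+\frac{|v_t|^4}{D^2}\right)\geq-CMD.
\end{equation*}
Since $\P(Y_t\in\mathcal B')\geq N^{-2}e^{-DL}$, we obtain $\P(F_t\geq M\Sigma/2)\geq e^{-CMD}$. Jensen's inequality gives $\|F\|_{MD_0}\geq\|F_t\|_{MD_0}\geq cM\Sigma$. This contradicts \eqref{eq:hyp} and proves the claim.

At $t=t_2$, the second condition defining $\mathcal B$ holds with high probability on $\cE$, by \eqref{eq:ibp2} with $u=\nabla U$, \eqref{eq:convex}, and \eqref{eq:hess}. So does the third, because $\E_\mu e^{U_t}\leq\E e^{2U_1}\leq M^{2D}$. We may therefore assume that $|\cH_{t_2}|^2\geq w^2/(MD)\geq cw/(ML\tau)$ on $\cE$.

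\step{Step 2: From the Hessian to an increment.}
The convex function $z\mapsto(r^2+|z|^2)^{1/2}$ has Hessian at least $1/(3r)$ on $\{|z|\leq r\}$. Applying It\^o's formula to this function of $v_t-v_{t_1}$ on $[t_1,t_1+\tau L^{-10}]$ gives
\begin{equation*}
\E_\mu\left[\1\{|v_{t_2}-v_{t_1}|\leq r\}|\cH_{t_2}|^2\right]\leq CL^{11}r\sqrt w/\tau.
\end{equation*}
Take $r=\sqrt w/(ML^{19})$. By Step 1, we may assume that $|v_{t_2}-v_{t_1}|>r$ on $\cE$. Lemma~\ref{lem:rank} and \eqref{eq:orth} give $|v_{t_2}-v_{t_1}|^2=n^2N(\xi(q_2)-\xi(q_1))+O(\omega w)$, and hence $q_2-q_1\succ q_1$.
\end{proof}

\subsection{Spectral localization}
On symmetric tensors, define $A_i$ by $A_ix^{\otimes\ell}:=\sqrt\ell\,x_ix^{\otimes(\ell-1)}$. Then $A_jA_j^*=1+A_j^*A_j$, and $\sum_jA_j^*A_j$ is multiplication by the degree. In particular, every Hilbert-valued function $\Xi$ on $V$ satisfies
\begin{equation}\label{eq:A}
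\sum_j|\nabla\Xi\,A_j^*|^2\leq P|\nabla\Xi|^2.
\end{equation}
Using $\delta$ for $G=Y_t/\sqrt t$ under $\mu$, set
\begin{equation*}
Z_{ij}(t):=\delta(\sqrt tA_j^*A_iv_t)=Y_t\cdot A_j^*A_iv_t-t\Tr\bigl(A_j^*A_i(\cH_t+v_t\otimes v_t)\bigr).
\end{equation*}
This matrix has three useful properties. First, $e^{U_t}Z(t)$ solves the backward heat equation, as $e^{U_t}$ does, so $Z$ is a $\mu$-martingale. Second, $U_t$ is invariant under a simultaneous rotation of $Y_t$ and of the quadratic term. The rotation of the $(i,j)$ plane acts on $V$ with generator $A_j^*A_i-A_i^*A_j$, and differentiation gives
\begin{equation}\label{eq:ward}
Z_{ij}(t)-Z_{ji}(t)=N(\lambda_i-\lambda_j)(\rho_t)_{ij}.
\end{equation}
Third, \eqref{eq:ibp2} and \eqref{eq:convex} bound $\E_\mu Z_{ij}(t)^2$ by the expectation of $P|A_iv_t|^2+(A_iv_t\cdot A_jv_t)^2/D+|A_i\cH_tA_j^*|^2$. Hence, for weights $\pi_{ij}\geq0$,
\begin{equation}\label{eq:Z}
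\E_\mu\sum_{i,j}\pi_{ij}Z_{ij}(t)^2\leq C\Bigl(\max_i\sum_j\pi_{ij}\Bigr)\E_\mu|v_t|^2+C\Bigl(\max_{i,j}\pi_{ij}\Bigr)\E_\mu\left[|\cH_t|^2+\frac{|v_t|^4}D\right].
\end{equation}

Set $h:=\min\{\pi,L^{10}\max\{\bar q^{p-2},(k/N)^{1/3}\}\}$. By \eqref{eq:qbar}, we have $c\bar q^{p-2}\leq h\prec\bar q^{p-2}$ and $w\prec Nh^3$. Moreover, $\lambda_j=2\cos\varphi_j+o(h^2)$ uniformly in $j$. Comparison with integrals gives, for every $i$,
\begin{equation}\label{eq:far}
\min_{j:|\varphi_i-\varphi_j|\geq h}|\lambda_i-\lambda_j|\geq ch^2
\qquad\text{and}\qquad
\frac1N\sum_{j:|\varphi_i-\varphi_j|\geq h}\frac1{(\lambda_i-\lambda_j)^2}\leq\frac Ch.
\end{equation}
For each integer $0\leq\alpha\leq\pi/h$, we call $I=\{j:|\varphi_j-\alpha h|\leq4h\}$ a \emph{window}, and $\{j:|\varphi_j-\alpha h|\leq2h\}$ its \emph{core}. With $\varsigma:=h+\sin(\alpha h)$, the cardinality $|I|$ is of order $Nh\varsigma^2$, and $\lambda$ varies by $O(h\varsigma)$ on $I$. Writing $\Delta:=(|I|\bar q^{p-2}/N)^{1/2}$, we have
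\begin{equation}\label{eq:scales}
w\prec|I|,\qquad\frac1{\tau|I|}\leq\omega,\qquad h\varsigma\prec\Delta\prec h\varsigma,\qquad\sqrt{w|I|}=Nn\bar q\Delta.
\end{equation}
Equations \eqref{eq:hess} and \eqref{eq:ward}--\eqref{eq:far} give
\begin{equation*}
\E_\mu\sum_{|\varphi_i-\varphi_j|\geq h}(\rho_{t_1})_{ij}^2\leq\frac C{N^2}\left(\frac{NL^2w}h+\frac{L^5w}{h^4\tau}\right)\leq CL^{-8}n^2\bar q^2
\end{equation*}
if $h<\pi$, and the sum is empty if $h=\pi$. By Lemma~\ref{lem:rank}, we may thus assume that $\sum_{|\varphi_i-\varphi_j|\geq h}m_{1,i}^2m_{1,j}^2=o(q_1^2)$ on $\cE$. It follows that
\begin{equation}\label{eq:core}
\text{on $\cE$, the core of some window carries a fraction $1-o(1)$ of $|m_1|^2$.}
\end{equation}

\subsection{Identities within a window}
Given $t_1,t_2$, write $Y_{t_a}=\iota_{a,1}G_1+\iota_{a,2}G_2$, where $\iota_1:=(\sqrt{t_1},0)$ and $\iota_2:=(\sqrt{t_1},\sqrt{t_2-t_1})$. The vector $G=(G_1,G_2)\in\R^2\otimes V$ has density $e^{U_{t_2}}$ with respect to the standard Gaussian measure. Put $T_i^a:=\iota_a\otimes A_iv_{t_a}$ and $Z^a:=Z(t_a)$. With $\hat\delta$ and $\delta$ now referring to this $G$, define
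\begin{equation*}
\hat Z_{ij}^a:=\hat\delta(A_j^*T_i^a)=Z_{ij}^a+T_i^a\cdot T_j^a
\qquad\text{and}\qquad
\check Z_{ij}^a:=\delta(A_j^*T_i^a)=\hat Z_{ij}^a-T_i^a\cdot T_j^2.
\end{equation*}
When a window $I$ is given, we restrict $i,j$ to $I$, view $T^a$ as the matrix with rows $T_i^a$, and set
\begin{equation*}
S_I:=\bigl(w^{-1/2}T^a,\ (w|I|)^{-1/2}Z^a\bigr)_{a\in\{1,2\}}
\qquad\text{and}\qquad
\mathcal N_I:=\E_\mu\left[|S_I|^2+\tau|\nabla S_I|^2\right].
\end{equation*}
We have
\begin{equation}\label{eq:slow}
\sum_I\mathcal N_I\leq CL^2.
\end{equation}
Indeed, the windows have bounded overlap, so the terms with $T^a$ are controlled by Lemma~\ref{lem:window}. By \eqref{eq:Z} and \eqref{eq:scales}, the martingale $((w|I|)^{-1/2}Z(t)|_{I\times I})_I$ has second moment at most $CL^2$ at some time in $[1-\tau/2,1-\tau/4]$. This bounds its second moment at earlier times, and also the time integral of its squared gradient. In particular, we may assume that $|S_I|\leq L^5$ for every $I$ on $\cE$.

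\begin{lemma}\label{lem:ibp}
Choose a deterministic subset $K$ of each window $I$. With high probability, every window with $|S_I|\leq L^5$ satisfies, for $a,b\in\{1,2\}$ and $B\in\{\mathrm{Id},T^a(T^a)^*/w\}$,
\begin{align}
\sum_{i\in I,\,j\in K}(B\check Z^a)_{ij}\hat Z_{ij}^b&=|K|\,(BT^a)\cdot T^b+O(\omega w|I|),\label{eq:iso}\\
\sum_{i\in I,\,j\in K}Z_{ij}^1\,T_i^1\cdot T_j^1&\geq-\omega w^{3/2}|I|^{1/2}.\label{eq:pos}
\end{align}
\end{lemma}

\begin{proof}
\step{Step 1: Proof of \eqref{eq:iso}.}
Let $\mathsf e$ be the difference of the two main terms in \eqref{eq:iso}, divided by $w|I|$. Since $w\prec|I|$, it is a polynomial in $S_I$ with tame coefficients. Let $\chi\geq0$ be a Lipschitz cutoff equal to $1$ for $|S_I|\leq L^5$ and to $0$ for $|S_I|\geq2L^5$. Put $\zeta:=\chi\mathsf e$ and $T':=\zeta BT^a$, so that $|T'|\prec\sqrt w|S_I|$, $|T'|\prec\sqrt w$, and $|\nabla T'|\prec\sqrt w|\nabla S_I|$.

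Apply \eqref{eq:ibp1} with $u=A_j^*T_i'$ and $u'=A_j^*T_i^b$, and sum over $i\in I$ and $j\in K$. On the left-hand side, the product rule gives
\begin{equation*}
\delta(A_j^*T_i')=\zeta(B\check Z^a)_{ij}-\sum_{l\in I}\nabla(\zeta B_{il})\cdot A_j^*T_l^a.
\end{equation*}
By \eqref{eq:A}, the last sums form a matrix of norm at most $C|T^a||\nabla\zeta|$ if $B=\mathrm{Id}$, and at most $C|T^a||\nabla(\zeta B)|$ otherwise. Its inner product with $\hat Z^b$ is $\prec w|I|^{1/2}|S_I||\nabla S_I|$ in absolute value. On the right-hand side, \eqref{eq:A} and the Cauchy--Schwarz inequality give
\begin{gather*}
\Bigl|\sum_{i,j}u\cdot u'-|K|\,T'\cdot T^b\Bigr|\leq C|T'||T^b|,\qquad
\sum_{i,j}|\Tr(\nabla u\nabla u')|\leq C|\nabla T'||\nabla T^b|,\\
\sum_{i,j}|\nabla U\cdot\nabla_uu'|=\sum_{i,j}|T_j^2\cdot\nabla T_i^bA_j^*T_i'|\leq C|T^2||T'||\nabla T^b|.
\end{gather*}
After division by $w|I|$, each error has expectation at most $\omega\mathcal N_I$, by \eqref{eq:scales}. Thus $\E_\mu\chi\mathsf e^2\leq\omega\mathcal N_I$. Sum over $I$, and use \eqref{eq:slow} and Markov's inequality.

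\step{Step 2: Proof of \eqref{eq:pos}.}
Here we use $G=Y_{t_1}/\sqrt{t_1}$ and a cutoff $\chi$ depending only on the part of $S_I$ with $a=1$. We write $T=T^1$, so that $T_j=A_j\nabla U$. Let $\mathsf e$ be the left-hand side of \eqref{eq:pos} divided by $w^{3/2}|I|^{1/2}$, and put $\zeta:=\chi\mathsf e_-$. Integration by parts gives
\begin{align*}
w^{3/2}|I|^{1/2}\,\E_\mu\zeta\mathsf e
&=\E_\mu\sum_{i,j}\left[\zeta\,(A_j^*T_i)\cdot\nabla^2U\,A_j^*T_i+T_j\cdot\nabla(\zeta T_i)A_j^*T_i\right]\\
&\stackrel{\eqref{eq:convex},\eqref{eq:A}}{\geq}-\E_\mu\left[\zeta|T|^4/D+C|T|^2|\nabla(\zeta T)|\right].
\end{align*}
Hence $\E_\mu\chi\mathsf e_-^2\leq\omega\mathcal N_I$, and we conclude as before.
\end{proof}

The errors in Lemma~\ref{lem:ibp} and in \eqref{eq:orth} are uniform in $K$ and $g$. By a union bound, we may use both for $N^{\varepsilon'}$ choices simultaneously, if $\varepsilon'>0$ is small enough.

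\subsection{The TAP equation and its stability}

\begin{lemma}\label{lem:tap}
Suppose that either \textup{(a)} $n/\bar q^{p-3}$ is negligible, or \textup{(b)} $k\succ N\bar q^{3(p-2)}$. Write $(t,q,s):=(t_1,q_1,s_1)$. We may assume that on $\cE$ there is $\Lambda$, with $\Lambda-\lambda_1\succ h^2$, such that $d_j:=\Lambda-\lambda_j$ and $\hat d_j:=d_j+ns$ satisfy
\begin{equation}\label{eq:tap}
\frac sN\sum_{j=1}^N\frac1{d_j\hat d_j}=(1+o(1))q
\qquad\text{and}\qquad
\frac{t\xi''(q)}N\sum_{j=1}^N\frac1{\hat d_j^2}\leq1+o(1).
\end{equation}
Moreover, $\sum_{j\leq k}m_{1,j}^2=ks/(Nd_1\hat d_1)+o(q)$.
\end{lemma}

\begin{proof}
\step{Step 1: Reduction to vectors.}
Work on $\cE$. Let $I$ be a window as in \eqref{eq:core}, chosen as a function of $m_1$. We restrict vectors to $I$. Since $|m_2-m_1|^2=o(q)$, the restricted vectors satisfy $m_a\cdot m_b=(1+o(1))q$. Let $\Pi$ be the projection onto $m_a$. By Lemma~\ref{lem:rank},
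\begin{equation*}
T^a(T^b)^*=n^2Ns_{\min\{a,b\}}\,m_am_b^{\mathsf T}+O(\omega w)
\qquad\text{and}\qquad
|(1-\Pi)T^a|\leq\omega\sqrt w.
\end{equation*}
Comparing the two choices of $B$ in \eqref{eq:iso}, with $a=b$ and $K=I$, gives $|(1-\Pi)\hat Z^a|^2\leq\omega w|I|$. Fix $i_0\in I$. By \eqref{eq:ward}, the matrix $\hat Z^a+N\rho_{t_a}\operatorname{diag}(\lambda-\lambda_{i_0})$ is symmetric. By Lemma~\ref{lem:rank} and \eqref{eq:scales}, its product with $1-\Pi$ has norm at most $\omega Nn\bar q\Delta$. It is therefore a multiple of $\Pi$ up to an error of this size. In other words, there are numbers $\Lambda_a$ such that, with $d_{a,j}:=\Lambda_a-\lambda_j$,
\begin{equation*}
\hat Z_{ij}^a\approx Nn\,m_{a,i}\,(d_{a,j}+ns_a)m_{a,j}
\qquad\text{and}\qquad
\check Z_{ij}^a\approx Nn\,m_{a,i}\bigl((d_{a,j}+ns_a)m_{a,j}-ns_am_{2,j}\bigr),
\end{equation*}
with errors of norm at most $\omega Nn\bar q\Delta$. The bounds $|S_I|\leq L^5$ and $w\prec|I|$ give $|d_{a,j}|+ns_a\prec\Delta$ on $I$.

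Insert these expressions into Lemma~\ref{lem:ibp}, with $B=\mathrm{Id}$. In sums where $m_{1,j}m_{2,j}$ multiplies a polynomial in $\lambda_j-\lambda_{i_0}$, equation \eqref{eq:orth}, applied to each monomial, allows us to replace it by $m_{1,j}^2$. We obtain
\begin{align}
\sum_{j\in K}m_{a,j}^2d_{a,j}(d_{a,j}+ns_a)&=|K|s_a/N+O(\omega\bar q\Delta^2),\label{eq:r1}\\
\sum_{j\in I}m_{1,j}^2d_{2,j}(d_{1,j}+ns_1)&=|I|s_1/N+O(\omega\bar q\Delta^2),\label{eq:r2}\\
\sum_{j\in K}m_{1,j}^2d_{1,j}&\geq-\omega\bar q\Delta.\label{eq:r3}
\end{align}
Note that $|I|s/N\geq cq\Delta^2$. Put $\Lambda:=\Lambda_1$. If $|K|\succ|I|$, then \eqref{eq:r1} gives $\sum_Km_{1,j}^2|d_j|\succ\bar q\Delta$, and \eqref{eq:r3} yields
\begin{equation}\label{eq:sign}
\max_{j\in K}d_j\succ\Delta.
\end{equation}

\step{Step 2: The window is at the upper edge.}
Suppose that the index of $I$ satisfies $\alpha\geq4$. The set $K:=\{j\in I:\varphi_j\leq(\alpha-3)h\}$ has at least $c|I|$ elements and carries mass $o(q)$. By \eqref{eq:sign}, the minimum $d_*$ of $d_j$ over the core satisfies $d_*\geq ch\varsigma$, and $|d_j|\leq Cd_*$ on $K$. Applying \eqref{eq:r1} to $K$ and then to the core gives
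\begin{equation*}
c|I|s/N\leq o(q)\,d_*(d_*+ns)\leq o(1)\,|I|s/N,
\end{equation*}
which is impossible. Hence $\alpha\leq3$, so $1\in I$ and $h^2\prec\Delta\prec h^2$.

We next show that $d_1\succ\Delta$. In case (b), apply \eqref{eq:sign} to $K=\{1,\ldots,k\}$, on which $d_j$ is constant. In case (a), we have $ns\leq\omega\Delta$. Let $K$ consist of the first $\lceil|I|/L'\rceil$ indices, with $L'$ tame. Then \eqref{eq:r1} gives $\max_K|d_j|\geq c\Delta(L')^{-1/2}$, while $d_j$ varies by at most $Ch^2(L')^{-2/3}$ on $K$. If $L'$ is large enough, these $d_j$ have the same sign and are comparable, and \eqref{eq:sign} gives the claim.

\step{Step 3: Comparison of the two times.}
Subtracting \eqref{eq:r1} from \eqref{eq:r2} now gives $|\Lambda_2-\Lambda_1|\leq\omega\Delta$. Partition $I$ into about $N^{\varepsilon'}$ intervals, on each of which $\lambda$ varies by at most $\omega\Delta$, such that $\{1,\ldots,k\}$ is a union of intervals. Apply \eqref{eq:r1} to each interval. For $\varepsilon'$ small enough, every union $K$ of intervals satisfies
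\begin{equation*}
\sum_{j\in K}m_{a,j}^2=\frac1N\sum_{j\in K}\frac{s_a}{d_j(d_j+ns_a)}+O(\omega\bar q).
\end{equation*}
This proves the last assertion, and the first relation in \eqref{eq:tap} with the sum restricted to $I$. By \eqref{eq:orth}, we have $\sum_{j\notin I}(m_{2,j}^2-m_{1,j}^2)\geq-\omega\bar q$. Using also the convexity of $\xi'$, we get
\begin{equation*}
\frac{s_2-s_1}{t\xi''(q)}\geq q_2-q_1\geq\frac1N\sum_{j\in I}\frac{s_2-s_1}{(d_j+ns_1)(d_j+ns_2)}-\omega\bar q.
\end{equation*}
Lemma~\ref{lem:move} and $s_2=(1+o(1))s_1$ give the second relation, again restricted to $I$. If $I$ is not the whole index set, then $\xi''(q)/h=o(1)$, and \eqref{eq:far} allows us to extend both sums.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
\step{Step 1: Assertion (1).}
Since $q\xi''(q)\geq2\xi'(q)$, equation \eqref{eq:tap} implies $\sum(d_j\hat d_j)^{-1}\geq(2-o(1))\sum\hat d_j^{-2}$. The ratio $\hat d_j/d_j$ is largest at $j=1$, so
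\begin{equation}\label{eq:d1}
d_1\leq2ns.
\end{equation}
In case (a), this contradicts $ns\leq\omega h^2$. Therefore case (a) holds along no subsequence, and $n\succ\bar q^{p-3}\succ(D/N)^\theta$. Since $\Sigma\leq D/n$, assertion (1) follows.

\step{Step 2: Assertion (2).}
If $p\geq4$, Step 1 and \eqref{eq:n} give $\bar q\prec\sq_D$. Thus case (b) applies when $k\geq D_0$. Keeping the first $k$ terms in the first relation of \eqref{eq:tap} and using \eqref{eq:d1}, we obtain
\begin{equation}\label{eq:flat}
n^2q^p\geq ck/N.
\end{equation}
If $ns\leq1$, at least $cN(ns)^{3/2}$ indices satisfy $\hat d_j\leq4ns$. The second relation in \eqref{eq:tap} then gives $q^{p-2}\leq C\sqrt{ns}$, that is, $n\geq cq^{p-3}$. This bound is immediate if $ns>1$. Together with \eqref{eq:flat}, it yields $n\geq c(k/N)^\theta$, which proves (2).

\step{Step 3: Assertion (3).}
We claim that the first $k$ terms of the nonincreasing sequence $1/(d_j\hat d_j)$ carry a fraction at least $c$ of its sum. Let $b$ be a large constant. If $\hat d_1\leq b\eta_k$, the claim follows from $\sum_{j>2k}d_j^{-2}\leq Ck/\eta_k^2$. Otherwise, write $\Lambda+ns=z+1/z$ with $z>1$. For the semicircle law $\mu_{\mathrm{sc}}$,
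\begin{equation*}
\int\frac{\mu_{\mathrm{sc}}(\d y)}{(z+1/z-y)^2}=\frac1{z^2-1}
\qquad\text{and}\qquad
\int\frac{\mu_{\mathrm{sc}}(\d y)}{(2-y)(z+1/z-y)}=\frac1{z-1}.
\end{equation*}
Let $o_b$ denote an error that vanishes as $N\to\infty$ and then $b\to\infty$. We have $\hat d_j=(1+o_b)(z+1/z-2\cos\varphi_j)$ for every $j$, and $d_j\geq(1-o_b)(2-2\cos\varphi_j)$ for $j>bk$. The second relation in \eqref{eq:tap} therefore gives $z^2-1\geq(1-o_b)t\xi''(q)$, and
\begin{equation*}
\frac s{qN}\sum_{j>bk}\frac1{d_j\hat d_j}\leq(1+o_b)\frac{t\xi'(q)}{q(z-1)}\leq(1+o_b)\frac{\xi'(q)}{q\xi''(q)}\left(1+\sqrt{1+\xi''(q)}\right).
\end{equation*}
By \eqref{eq:M}, the last function of $q$ is less than $1$ on $(0,1]$, and its limit at $0$ is $2/(p-1)<1$. Fix $b$ so large that the right-hand side is at most $1-c$. The first $bk$ terms then carry a fixed fraction of the sum, and the claim follows by monotonicity.

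By the claim, Lemmas~\ref{lem:rank} and~\ref{lem:tap}, and \eqref{eq:flat}, we have $\E_\mu[Q_k\,|\,Y_{t_1}]\geq2Q$ on $\cE$, where $Q:=c(k/(Nn^2))^{1/p}$. Hence $\mu(Q_k\geq Q)\geq N^{-2}$. Since $\E(\d\mu/\d\P)^2\leq M^{2D}$, the Cauchy--Schwarz inequality gives $\E\la\1\{Q_k\geq Q\}\ra\geq N^{-4}M^{-2D}\geq N^{-D_0}$. As $n\leq2D_0/\Sigma$, this proves (3).

\step{Step 4: The case $\lambda=0$.}
Use the single window $I=\{1,\ldots,N\}$. The first two relations in \eqref{eq:scales} hold because $n\prec1$ and $w\leq Cn^2N$. Localization and \eqref{eq:qbar} are not needed, and \eqref{eq:sign} with $K=I$ replaces Step 2 of Lemma~\ref{lem:tap}. We obtain \eqref{eq:tap}, \eqref{eq:d1}, and \eqref{eq:flat} with $k=N$. Thus $n\geq c$, and $\Sigma\leq CD_0$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

\subsection{A fixed spectrum}

\begin{proposition}\label{prop:moments}
Fix $\varepsilon>0$. If $\lambda$ is regular, or if $\lambda=0$ and $\theta=0$, then $\Sigma_D(\lambda)\prec E_D$ uniformly in $D\geq N^\varepsilon$. If $\lambda$ is regular and $p\geq4$, there is a single tame sequence $A\geq1$ such that, for all sequences $k\leq2N/L$ and $D\geq N^\varepsilon$ with $k\prec D$,
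\begin{equation}\label{eq:moments}
\Sigma_D(\lambda^{[k]})\leq AE_D\qquad\text{for large }N.
\end{equation}
\end{proposition}

\begin{proof}
Let $\vartheta:=\theta$ if $\theta>0$, and let $\vartheta\in(0,\frac12)$ be arbitrary otherwise. Given $k$ and $D$, let $D_0$ maximize
\begin{equation*}
r(D'):=\Sigma_{D'}(\lambda^{[k]})\big/\bigl(N^\vartheta(D')^{1-\vartheta}\bigr)\qquad\text{over }D'\geq D.
\end{equation*}
By \eqref{eq:Sigma}, the maximum exists, and $r(D_0)\leq C$ if $D_0\geq N$. If $D_0\leq N$ and $r(D_0)\geq1$, then \eqref{eq:hyp} holds with $M=L$, since $\Sigma_{LD_0}\leq L^{1-\vartheta}\Sigma_{D_0}$. Proposition~\ref{prop:key}(1) thus gives $r(D_0)\prec1$ in every case. Taking $k=1$, and $\vartheta$ arbitrarily small when $\theta=0$, proves the first assertion.

For $p\geq4$, it also follows that the supremum of $r(D')$ over all $k\leq2N/L$ and $D'\geq\max\{k,N^\varepsilon\}$ is tame. This supremum bounds $r(D_0)$ when $D_0\geq k$. When $D_0<k$, Proposition~\ref{prop:key}(2) gives $r(D_0)\leq C$.
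\end{proof}

\subsection{Dependence on the spectrum}

\begin{lemma}\label{lem:shift}
For $N^\varepsilon\leq k\leq N$, we have $\sqrt{Nk}\,(\E\la Q_k\ra)^{p/2}\leq C(\Sigma_k+k)$.
\end{lemma}

\begin{proof}
We may assume that $Q:=\frac12\E\la Q_k\ra\geq1/N$. We have $\E\la\1\{Q_k\geq Q\}\ra\geq Q$. A net of the unit sphere of $\R^k$ with at most $5^k$ points therefore contains a vector $e$ such that $\E\la\1\{x\cdot e\geq\sqrt Q/2\}\ra\geq2\cdot6^{-k}$. By \eqref{eq:Sigma}, the set $\mathcal A$ of those $Y$ for which
\begin{equation*}
\la\1\{x\cdot e\geq\sqrt Q/2\}\ra\geq6^{-k}\qquad\text{and}\qquad X\geq X_*-8\Sigma_k
\end{equation*}
has probability at least $6^{-k}-8^{-k}\geq7^{-k}$. On the translate $\mathcal A+\sqrt k\,e^{\otimes p}$, we have $X-X_*\geq c\sqrt{NkQ^p}-8\Sigma_k-Ck$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, this translate has probability at least $49^{-k}\exp(-k)$. Comparing with the definition of $\Sigma_k$ proves the lemma.
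\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Proposition~\ref{prop:moments} with $D=N^\varepsilon$, for arbitrary $\varepsilon>0$, and \eqref{eq:Sigma} give $\|X(\lambda)-\E X(\lambda)\|_r\prec N^\theta$. This settles the case $\varkappa=0$.

Let $\varkappa=1$, and let $\lambda,\tilde\lambda$ be regular. Lemmas~\ref{lem:ward} and~\ref{lem:shift} and Proposition~\ref{prop:moments} give $\E\la x_j^2\ra\leq\E\la Q_j\ra/j\prec N^\varepsilon\sq_j/j$ for every $j$. By convexity in the spectrum and \eqref{eq:rigid},
\begin{equation*}
\E X(\lambda)-\E X(\tilde\lambda)\leq\frac N2\sum_{j=1}^N\E\la x_j^2\ra\,|\lambda_j-\tilde\lambda_j|\prec N^\varepsilon\Bigl(1+\sum_{j\leq N/2}\frac{E_j}{j^2}\Bigr)\prec N^{\theta+\varepsilon}.
\end{equation*}
Hence $\E[X_{N,\beta}\,|\,J]$ varies by at most $N^{\theta+o(1)}$ on the rigidity event. The complementary event contributes $o(1)$, because $\|X_{N,\beta}\|_{2r}$ grows polynomially in $N$.
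\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section, we assume \eqref{eq:M} and $\beta_0>1$, and we fix a regular $\lambda$ and $\varepsilon>0$. The cost of flattening is
\begin{equation*}
\Gamma_k:=\E X(\lambda)-\E X(\lambda^{[k]})\geq0.
\end{equation*}
We show that $\Gamma_k\succ E_k$ by downward induction on $k$.

\subsection{One step of the induction}
Let $N^{2\varepsilon}\leq k'\leq k\leq2N/L$, with $k/k'$ bounded. Write $\lambda':=\lambda^{[k']}$, and let $\la\cdot\ra$ refer to $\lambda'$. With $A$ as in \eqref{eq:moments}, set $D_1:=k/(AL^2)^2$.

\begin{lemma}\label{lem:mass}
Outside an event of $\E\la\cdot\ra$-probability $5e^{-D_1}$, we have
\begin{equation}\label{eq:mass}
Q_k\geq c\,\frac{\Gamma_k-\Gamma_{k'}-E_k/L}{N\eta_k}
\qquad\text{and}\qquad
Q_{2k'}\leq C\,\frac{\Gamma_{k'}+E_k/L}{N\eta_{k'}}.
\end{equation}
The first inequality also holds for $k'=1$.
\end{lemma}

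\begin{proof}
For any $\tilde\lambda\in\R^N$, Markov's inequality shows that
\begin{equation}\label{eq:chernoff}
\frac N2\sum_j(\tilde\lambda_j-\lambda_j')x_j^2\leq X(\tilde\lambda)-X(\lambda')+D_1/\beta
\end{equation}
outside a set of Gibbs probability $e^{-D_1}$. By \eqref{eq:Sigma} and \eqref{eq:moments}, the centered free energies for $\lambda$, $\lambda'$, and $\lambda^{[k]}$ have $L^{D_1}$ norm at most $4E_k/L^2$. Each is thus $O(E_k/L^2)$ outside an event of probability $e^{-D_1}$. Taking $\tilde\lambda=\lambda^{[k]}$ gives the first inequality.

For the second, obtain $\tilde\lambda$ from $\lambda$ by replacing its first $2k'$ entries by their average. Near the edge, $2-2\cos\varphi_j$ is asymptotic to a constant times $(j/N)^{2/3}$, and $\frac35\,2^{2/3}<1$. Hence $\tilde\lambda_j-\lambda_j'\geq c\eta_{k'}\1\{j\leq2k'\}$. By convexity, $X(\tilde\lambda)$ is at most an average of free energies for permutations of $\lambda$, each distributed as $X(\lambda)$. This average has mean $\E X(\lambda)$ and obeys the same $L^{D_1}$ bound. Apply \eqref{eq:chernoff} again.
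\end{proof}

\begin{lemma}\label{lem:step}
Let $K\subset\{2k'+1,\ldots,N\}$ and $Q>0$. Suppose that $\sum_{j\in K}x_j^2\geq Q$ outside an event of $\E\la\cdot\ra$-probability $5e^{-D_1}$. Suppose also that, for a constant $b>1$,
\begin{equation}\label{eq:nu}
\frac b{NQ}\sum_{j\in K}\frac1{\lambda_1'-\lambda_j'}\leq\nu\leq\beta
\qquad\text{and}\qquad
\nu\prec(k'/N)^\theta.
\end{equation}
Then
\begin{equation}\label{eq:step}
\Gamma_{k'}+E_k/L\geq cE_{k'}\left((k'/N)^\theta/\nu\right)^{2/p}.
\end{equation}
\end{lemma}

\begin{proof}
Write $X=X(\lambda')$. Put $D_0:=D_1/L^2$, $y:=D_0/\nu$, and $\Psi(X):=\exp(\nu\min\{X-X_*,y\})$. Since $\nu\leq\beta$, equation \eqref{eq:ward0} gives
\begin{equation*}
\nu\,\E\left[\Psi\,\1\{X<X_*+y\}\la x_1^2x_j^2\ra\right]\leq\frac{\E\Psi\la x_1^2\ra}{N(\lambda_1'-\lambda_j')}\qquad\text{for every }j\in K.
\end{equation*}
Let $\mathcal G:=\{X<X_*+y,\ \sum_Kx_j^2\geq Q\}$. Summing over $j$ yields $\E\Psi\la x_1^2\1_{\mathcal G}\ra\leq b^{-1}\E\Psi\la x_1^2\ra$. By Lemma~\ref{lem:ward}, we also have $\E\Psi\la x_1^2\ra\geq\E\Psi/N\geq1/(2N)$. Therefore
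\begin{equation*}
e^{D_0}\left(\P(X\geq X_*+y)+5e^{-D_1}\right)\geq\E\Psi\la x_1^2\1_{\mathcal G^c}\ra\geq\frac{1-b^{-1}}{2N}.
\end{equation*}
It follows that $\P(X\geq X_*+y)\geq e^{-2D_0}$, and so $\Sigma_{D_0}(\lambda')\geq e^{-2}D_0/\nu\succ E_{D_0}$.

By \eqref{eq:moments}, we have $\Sigma_{MD_0}(\lambda')\leq AM^{1-\theta}E_{D_0}$. Since $\theta>0$, condition \eqref{eq:hyp} holds for a sufficiently large tame $M$. Proposition~\ref{prop:key}(3) gives $Q_{k'}\geq c(k'/(N\nu^2))^{1/p}$ with probability at least $N^{-D_0}>5e^{-D_1}$. Some configuration thus satisfies both this bound and the second inequality in \eqref{eq:mass}. Comparing the two gives \eqref{eq:step}.
\end{proof}

\begin{proposition}\label{prop:induction}
There are constants $B_0>1$ and $c_*>0$ with the following property. Set $k_0:=\lceil N/L\rceil$, $k_{i+1}:=\lceil k_i/B_0\rceil$, and $r_*:=c_*L^{-2\theta/p}$. Then $\Gamma_{k_i}\geq r_*E_{k_i}$ whenever $k_i\geq N^{2\varepsilon}$.
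\end{proposition}

\begin{proof}
\step{Step 1: The first scale.}
Take $k=k'=k_0$. We may assume that $\Gamma_k\leq E_k$, so that \eqref{eq:mass} gives $Q_{2k}\leq C\sq_k=o(1)$. Let $K:=\{j>2k\}$ and $Q:=1-C\sq_k$. We have
\begin{equation*}
\lim_{N\to\infty}\frac1N\sum_{j\in K}\frac1{\lambda_1'-\lambda_j'}=\int\frac{\mu_{\mathrm{sc}}(\d y)}{2-y}=1.
\end{equation*}
Because $\beta_0>1$, condition \eqref{eq:nu} holds with $\nu=\beta_0$. Equation \eqref{eq:step} gives $\Gamma_{k_0}\geq r_*E_{k_0}$ for a suitable $c_*$.

\step{Step 2: The subsequent scales.}
Suppose that, along a subsequence, consecutive scales $k>k'\geq N^{2\varepsilon}$ satisfy $\Gamma_k\geq r_*E_k$ and $\Gamma_{k'}<r_*E_{k'}$. Since $Lr_*\to\infty$, equation \eqref{eq:mass} gives $Q_k\geq cr_*\sq_k$ and $Q_{2k'}\leq Cr_*\sq_{k'}$, with constants independent of $B_0\geq16$. Fix $B_0$ so large that the second bound is at most half of the first. Lemma~\ref{lem:step} then applies with $K=\{2k'+1,\ldots,k\}$, $Q=cr_*\sq_k/2$, and
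\begin{equation*}
\nu=C(k/N)^\theta/r_*\leq CL^{-\theta(1-2/p)}=o(1).
\end{equation*}
It gives $\Gamma_{k'}\geq cr_*^{2/p}E_{k'}$. As $r_*\to0$ and $p>2$, this contradicts $\Gamma_{k'}<r_*E_{k'}$.
\end{proof}

\subsection{Proofs of the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Theorem~\ref{thm:upper}, it suffices to prove \eqref{eq:anti} for a regular spectrum $\lambda$. Let $k$ be the smallest scale $k_i\geq N^{2\varepsilon}$. Proposition~\ref{prop:induction} and Lemma~\ref{lem:mass}, with $k'=1$, give $\la Q_k\ra\geq cr_*\sq_k$ with probability $1-o(1)$. On this event, $\la x_i^2\ra\geq\sq_1N^{-3\varepsilon}$ for some $i\leq k$.

Let $e_i$ be the $i$th basis vector, and view $X$ as a convex function of the standard normal variable $Y\cdot e_i^{\otimes p}$, with the orthogonal coordinates fixed. When $\la x_i^2\ra\geq\sq_1N^{-3\varepsilon}$, we have
\begin{equation*}
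(X')^2+X''/\beta=\gamma_p^2N\la x_i^{2p}\ra\geq2b^2,\qquad\text{where}\quad b:=cN^{\theta-3p\varepsilon/2}.
\end{equation*}
Thus either $|X'|\geq b$, or $|X'|<b$ and $X''\geq b^2$. By convexity, the set where $|X'|\geq b$ and $|X-y|\leq u$ has Lebesgue measure at most $4u/b$. The set where $|X'|<b$ and $X''\geq b^2$ has measure at most $2/b$. A union bound over $i$ gives
\begin{equation*}
\sup_y\P(|X-y|\leq u)\leq o(1)+k(4u+2)/b.
\end{equation*}
For small $\varepsilon$ and $u=N^{\theta-3p\varepsilon}$, the right-hand side tends to zero. Since $\varepsilon$ is arbitrary, \eqref{eq:anti} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Fix a regular $\lambda$. Proposition~\ref{prop:induction} and Lemmas~\ref{lem:mass} and~\ref{lem:shift} give $\Sigma_k+k\succ E_k$ at each scale $k=k_i\geq N^{2\varepsilon}$. By monotonicity of $\Sigma_D$ and Proposition~\ref{prop:moments}, we have $E_D\prec\Sigma_D\prec E_D$ for $D=N^b$ and every fixed $b\in(0,1)$. The Markov and Paley--Zygmund inequalities give
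\begin{equation*}
\P(X-X_*\geq e\Sigma_D)\leq e^{-D}
\qquad\text{and}\qquad
\P(X-X_*\geq\Sigma_D/2)\geq\tfrac14(\Sigma_D/\Sigma_{2D})^{2D}\geq N^{-D}.
\end{equation*}
Also $|\E X-X_*|\prec N^\theta$. Let $b$ approach $a/(1-\theta)$ from each side, and note that $1/(1-\theta)=3(p-2)/(2p-3)$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:rank}}\label{app}

Condition on $(t_a,Y_{t_a})$ under $\mu$, and write $\mathbf E$ for the conditional expectation, $v:=v_{t_a}$, and $g:=f/n$. With high probability, we have $\mathbf E(g-1)^2\leq\omega$, and the covariance $\mathsf C$ of $f\phi(x)$ satisfies $|\mathsf C|\leq\omega w$. We assume these bounds and $w/8\leq|v|^2\leq L^{10}w$.

\step{Step 1: Concentration of the overlap.}
Let $(g',x')$ be a conditionally independent copy of $(g,x)$, and put $R:=x\cdot x'$ and $W_\ell:=gg'R^\ell$. The inner product of two independent vectors with mean $v$ and covariance $\mathsf C$ has variance $|\mathsf C|^2+2v\cdot\mathsf Cv$. Applying this in each degree gives $\Var W_\ell\leq\omega\bar q^{2p}$ whenever $\gamma_\ell>0$; only such $\ell$ are considered below. Moreover, $\sum_\ell\gamma_\ell^2\mathbf EW_\ell=|v|^2/(n^2N)$, $\mathbf EW_\ell\geq0$, and $|W_\ell|\leq|W_p|$. Therefore $q:=(\mathbf EW_p)^{1/p}$ satisfies $c\bar q\leq q\prec\bar q$.

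Choose an event $\mathcal G=\{|g-1|\leq\omega\}$ of conditional probability at least $1-\omega$, and let $[\,\cdot\,]$ denote the average conditioned on $\mathcal G$, for each copy. Then
\begin{equation}\label{eq:Rconc}
[(R^\ell-\mathbf EW_\ell)^2]\leq\omega q^{2p}
\qquad\text{and hence}\qquad
[(|R|-q)^{2p}]\leq\omega q^{2p}.
\end{equation}
The variable $e:=1-\1_{\mathcal G}/(g\,\mathbf E\1_{\mathcal G})$, taken to be $1$ outside $\mathcal G$, satisfies $\mathbf Ee^2\leq\omega$. For $\ell=2$ and for the degrees under consideration,
\begin{equation*}
\bigl|\mathbf E(gx^{\otimes\ell})-[x^{\otimes\ell}]\bigr|^2=\mathbf E(ee'W_\ell)\leq\omega(\mathbf EW_\ell^2)^{1/2}.
\end{equation*}
Since $|W_2|\prec|W_p|^{2/p}$, we obtain $|v-n[\phi(x)]|\leq\omega\sqrt w$ and $|\rho_{t_a}-n\mathsf A|\leq\omega n\bar q$, where $\mathsf A:=[xx^{\mathsf T}]$.

\step{Step 2: The matrix $\mathsf A$ is close to rank one.}
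We argue as for the Welch bounds \cite{welch}. The symmetrization of $\mathsf A\otimes\mathsf A$ has squared norm $\frac13(\Tr\mathsf A^2)^2+\frac23\Tr\mathsf A^4$, and $|[x^{\otimes4}]|^2=[R^4]$. Thus
\begin{equation*}
(\Tr\mathsf A^2)^2=[x\cdot\mathsf Ax]^2\leq[(x\cdot\mathsf Ax)^2]\leq[R^4]^{1/2}\left(\tfrac13(\Tr\mathsf A^2)^2+\tfrac23\Tr\mathsf A^4\right)^{1/2}.
\end{equation*}
Since $\Tr\mathsf A^2=[R^2]$, equation \eqref{eq:Rconc} gives $\Tr\mathsf A^4\geq(1-\omega)(\Tr\mathsf A^2)^2$. A top unit eigenvector $u$ of $\mathsf A$ therefore satisfies $|\mathsf A-quu^{\mathsf T}|\leq\omega q$ and $\mathsf A\succeq(1-\omega)quu^{\mathsf T}$.

\step{Step 3: The higher moments.}
Put $y:=u\cdot x$ and $y':=u\cdot x'$. Step 2 gives $[(R-yy')^2]\leq\omega q^2$. We also have $[(yy')^{2p-2}]=[y^{2p-2}]^2\leq[R^{2p-2}]\leq Cq^{2p-2}$. By the Cauchy--Schwarz inequality, $[|R^\ell-(yy')^\ell|]\leq\omega q^p$. Consequently,
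\begin{equation*}
\bigl|[x^{\otimes\ell}]-[y^\ell]u^{\otimes\ell}\bigr|^2=[R^\ell]-[y^\ell]^2\leq\omega q^p.
\end{equation*}
By \eqref{eq:Rconc}, the product $(yy')^\ell$ is within $\omega q^p$ of a constant in $L^1$. Using a third independent copy, we get
\begin{equation*}
[|y^\ell-(y')^\ell|]^2\leq2[|y|^\ell]\,[|y^\ell-(y')^\ell|]\leq\omega q^p.
\end{equation*}
Hence there is $y_*\in[-1,1]$ such that $|y_*^\ell-[y^\ell]|\leq\omega q^{p/2}$ for all degrees $\ell$ under consideration. The case $\ell=p$ gives $y_*^2=(1+O(\omega))q$. The vector $m_a:=y_*u$ has the three required properties.\qed

\end{document}
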